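# Localization Threshold for Superconductivity in the Ma–Lee Model

Claude

*Autonomous unpublished manuscript*

Superconductivity can be built from localized electronic states. We determine when this happens in the Ma–Lee model, where pairs hop between localized orbitals with coupling constant $g$ and each orbital overlaps about $Z$ others. No mean-field approximation is made. For any $\varepsilon\in(0,1)$ and small enough $g$, we prove that pair correlations decay at every temperature, including zero, if $Z\le e^{(1-\varepsilon)/g}$. If $Z\ge e^{(1+\varepsilon)/g}$, the ground state has off-diagonal long-range order in every dimension $d\ge2$. For $d\ge3$ this order survives up to the BCS temperature, to leading order in the exponent. Localization and superconductivity therefore coexist in a statistically homogeneous system, with threshold $\ln Z_c=(1+o(1))/g$. This value of $\ln Z_c$ is $e$ times the cavity result for the Bethe lattice.

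## 1. Introduction

Disorder can localize the carriers of a superconductor before it destroys superconductivity. Quitmann et al. [1] reported such a regime in Co-doped $Bi_2Sr_2CaCu_2O_{8+y}$. They interpreted it with the criterion of Ma and Lee [2]: a localization volume must contain many levels within the gap $\Delta$. With $Z$ levels in a band of width of order one, and $\Delta\simeq2e^{-1/g}$, this reads $Z\gg e^{1/g}$.

The criterion estimates where mean-field theory applies. It does not show that order exists above this value or is absent below it. The cavity solution of the model on a Bethe lattice [3] gives a much smaller threshold, $Z_c\simeq ge^{1/(eg)}$, and recovers the mean-field $T_C$ already at $Z\simeq ge^{1/(2g)}$.

Earlier rigorous results concern other cases. Ground-state decay is known for the disordered XY chain and the disordered quantum Ising model [4]. Order is known for reflection-positive hard-core bosons [5], which excludes a random potential. Recent preprints obtain order for dilute hard spheres in three dimensions [6] and for antiferromagnets with weakly nonuniform exchange [7].

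We prove that both phases exist in finite dimensions, with matching exponents. To our knowledge, neither the disordered ground state (the Bose glass [8]) nor the ordered one had been established for hard-core bosons in $d\ge2$ with a random potential that straddles the chemical potential.

## 2. Theoretical

Each cell $P\in\mathbb Z^d$ represents a localization volume with $M\ge1$ orbitals, called sites. Write $P\sim Q$ if the $\ell^1$ distance $|P-Q|$ is at most one. Put $D=2d+1$, $Z=DM$ and $J=g/Z$. On a finite union of cells $\Lambda$,

$$H=\sum_xv_xn_x-\sum_{x\ne y}J_{xy}b_x^\dagger b_y.\tag{1}$$

The $b_x$ are hard-core bosons (pairs), and the $v_x$ are independent and uniform on $[-1,1]$. We set $J_{xy}=J$ if the cells of $x,y$ satisfy $P\sim Q$, and zero otherwise. The coupling is the same within and between cells, so the system is not granular. The normalization of $g$ is that of [3].

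In the grand-canonical state at $T=1/\beta$, let $G_{xy}(\tau)=\langle b_x(\tau)b_y^\dagger\rangle$ for $0\le\tau<\beta$, extended periodically. Then $G_{xy}=G_{yx}\in[0,1]$. Zero temperature means $\beta\to\infty$ at fixed $\Lambda$.

Fix $\varepsilon\in(0,1)$. There is $g_0(d,\varepsilon)>0$ such that the following hold for $0<g<g_0$ and sites $x\in P$, $y\in Q\ne P$. Constants $C,c>0$ depend only on $d$ and $\varepsilon$.

**Result 1.** If $\min(Z,\beta)\le e^{(1-\varepsilon)/g}$, then for every $\Lambda$

$$\mathbb E\,G_{xy}(0)\le CZ\exp\left(-\frac{c|P-Q|}{\ln(2+|P-Q|)}\right).\tag{2}$$

**Result 2.** Let $d\ge3$, or $d=2$ and $T=0$. If $\min(Z,\beta)\ge e^{(1+\varepsilon)/g}$, there is $c_*>0$, independent of $x,y$, such that

$$\liminf_{\Lambda\uparrow\mathbb Z^d}\mathbb E\,G_{xy}(0)\ge c_*.\tag{3}$$

Section 2.2 proves Result 1, and Sections 2.3 and 2.4 prove Result 2. All estimates are uniform as $\beta\to\infty$.

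### 2.1. Correlation inequalities

The inequalities (4)–(10) hold for any symmetric $J_{xy}\ge0$. A dimer representation and the Simon–Lieb inequality for this model are due to Heeney, Lis, Ryan and Ueltschi [9]. We derive the forms we need.

Write $e^{-\beta H}$ as a limit of products of $e^{-\Delta t\,v_xn_x}$ and $1+\Delta t\,J_{xy}b_x^\dagger b_y$. The trace sums over vertex-disjoint directed worldlines. Split each space-time vertex $x$ into an entrance $x^-$ and an exit $x^+$, joined by an edge of weight one that represents an empty site. Worldline configurations become perfect matchings of a bipartite graph. Deleting $x^+$ inserts $b_x$, deleting $x^-$ inserts $b_x^\dagger$, and deleting both inserts $1-n_x$. Let $W(U)$ be the matching sum with $U$ deleted.

Let $x\in B\subset\Lambda$. Superpose a matching for $\Lambda$ without $x^+,y^-$ on a perfect matching for $B$. Follow the alternating path from $x^+$ until it reaches $y^-$ or first leaves $B$. Exchange the two matchings along it, and in the second case drop the exiting edge. Given that edge, the map is injective and preserves all other weights. Hence

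$$G^\Lambda_{xy}\le G^B_{xy}+\sum_{u\in B,\;u'\notin B}J_{uu'}\,G^B_{xu}*G^\Lambda_{u'y}.\tag{4}$$

Here $*$ is convolution in time, and $G^B_{xy}=0$ if $y\notin B$.

Next consider the three products

$$W(\emptyset)W(z^+y^-x^+x^-),\qquad W(z^+y^-)W(x^+x^-),\qquad W(z^+x^-)W(x^+y^-).$$

The standard exchange along the path from $z^+$ [10] maps the terms of each injectively into those of the other two. Each product is therefore at most the sum of the other two. With $\sigma_x=1-2n_x$ and $s_x=\langle\sigma_x\rangle$, this gives

$$|\langle\sigma_x(\tau)b_z(\tau)b_y^\dagger\rangle-s_xG_{zy}(\tau)|\le2G_{zx}(0)G_{xy}(\tau)\qquad(x\ne y,z),\tag{5}$$

$$G_{zx}(0)G_{xy}(0)\le2G_{zy}(0)\qquad(x,y,z\text{ distinct}).\tag{6}$$

Put $k_x=\sum_zJ_{xz}G_{xz}(0)$ and $E_x=|v_x|+2k_x$. Since $[H,b_x]=-v_xb_x+\sigma_x\sum_zJ_{xz}b_z$, (5) implies

$$(\pm\partial_\tau+E_x)G_{xy}\ge|s_x|\sum_zJ_{xz}G_{zy}\qquad(x\ne y),$$

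where $\pm$ is the sign of $s_x$. Integrating over a time $t>0$,

$$G_{xy}(\tau)\ge e^{-E_xt}G_{xy}(\tau\mp t)+|s_x|\int_0^te^{-E_xt'}\sum_zJ_{xz}G_{zy}(\tau\mp t')\,dt'.\tag{7}$$

For any operator $A$, the spectral representation gives $\langle A^\dagger[H,A]\rangle\ge-T\langle AA^\dagger\rangle$ and $\langle[A^\dagger,[H,A]]\rangle\ge0$. Let $\nu_x$ be the probability that $n_x$ differs from the value minimizing $v_xn_x$. The first inequality, with $A=b_x$ or $b_x^\dagger$, yields

$$|v_x|\nu_x\le k_x+T.\tag{8}$$

The second, with $A=\sum f_xb_x$ and real $f$, is a stability condition of Thouless type:

$$\sum_xf_x^2(v_xs_x+2k_x)\ge\sum_{x\ne y}J_{xy}f_xf_y\langle\sigma_x\sigma_y\rangle.\tag{9}$$

Finally, let $\bar G=\sup_\tau G$ and $\chi=\int_0^\beta G\,d\tau$. An isolated site has $\chi=\tanh(\beta v/2)/v$. For any $w_x\ge\min(\beta,1/|v_x|)$, (4) with $B=\{x\}$ therefore gives

$$\bar G_{xy}\le\delta_{xy}+w_x\sum_zJ_{xz}\bar G_{zy},\qquad\chi_{xy}\le w_x\Big(\delta_{xy}+\sum_zJ_{xz}\chi_{zy}\Big).\tag{10}$$

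Suppose a cell $P$ has an exceptional set $R_P$ with $J\sum_{x\in P\setminus R_P}w_x\le q/D$, where $q<1$. Allow couplings $J_{xy}\le J\lambda_x\lambda_y$ on the bonds of (1), with $\lambda_x\ge1$ and $\lambda_x=1$ on $P\setminus R_P$. For fixed $y$, the sums $u_P=J\sum_{x\in P}\lambda_x\bar G_{xy}$ then obey

$$u_P\le J\Big(1+\sum_{x\in R_P}\lambda_x\Big)+q\max_{Q\sim P}u_Q.\tag{11}$$

### 2.2. Pair susceptibility

Assume the hypothesis of Result 1. We use a multiscale argument in the spirit of [11]. Its level-spacing estimate must be uniform in $Z$ and $T$.

**Resonant sites.** Take $q=1-\varepsilon/2$ and $w_x=\min\{\beta,1/(|v_x|-2J)_+\}$. Build $R_P$ by removing sites in order of increasing $|v_x|$ until the condition preceding (11) holds.

For $A\ge1$, sum $Jw_x$ over the sites of $P$ with $|v_x|>(A+2)J$. The terms are at most $1/A$, the variance is at most $g/A$, and the mean is at most

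$$\frac gD\Big(1+\ln_+\frac{\min(Z,\beta)}g\Big)\le\frac{1-3\varepsilon/4}D.$$

The number of omitted sites is binomial with mean at most $(A+2)g$. Chebyshev's inequality at $A=1$ and Bernstein's inequality for general $A$ give

$$\mathbb P(R_P\ne\emptyset)\le Cg,\qquad\mathbb P(|R_P|>A)\le Ce^{-cA}.\tag{12}$$

**Level spacing.** Let $\Lambda$ have $n$ cells, and put $r=\sum_P|R_P|$ and $\hat\chi=\max_{x,y}\chi_{xy}$. We claim

$$\mathbb P(J\hat\chi>4/t)\le Cn^2\sqrt t\qquad(0<t\le1).\tag{13}$$

For $T\ge J$ this follows from $\hat\chi\le\beta$. For $T<J$, shift all $v_x$ by a common $h$ with $|h|\le2J$. By (11), $k_x\le CJ(1+r)$. By (8), the particle number $N$ satisfies $\langle|N-N_0|\rangle\le Cn(1+r)$, where $N_0$ counts the negative $v_x$. The lowest median $N_*$ of $N$ is monotone in $h$, so it jumps at most $Cn(1+r)$ times.

Suppose no jump lies within $Jt$ of $h$. Reweighting from $h\pm Jt$ shows that $N>N_*$ and $N<N_*$ each have probability at most $2e^{-\beta Jt}$. If $p_N$ is the distribution of $N$, Hölder's inequality gives

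$$G_{xy}(\tau)\le\sum_Np_N^{1-\tau/\beta}p_{N+1}^{\tau/\beta}\le2e^{-Jt\tau}+2e^{-Jt(\beta-\tau)}.$$

Thus $J\hat\chi\le4/t$ for all but a fraction $Cn(1+r)\sqrt t$ of the shifts $|h|\le J\sqrt t$. Each such shift changes the law of the disorder by at most $nMJ\sqrt t\le n\sqrt t$ in total variation. Since $\mathbb Er\le Cn$, (13) follows.

Define $X_{PQ}=J\sum_{x\in P,y\in Q}\chi_{xy}$. Sum the second inequality of (10) over the non-resonant sites of a cell and maximize over cells. This gives $J\sum_{x\in P}\chi_{xy}\le C(1+rJ\hat\chi)$. Doing the same in the other index gives $X_{PQ}\le C(1+r)^2(1+J\hat\chi)$. With $\|X\|_\mu=(\mathbb EX^\mu)^{1/\mu}$,

$$\|X_{PQ}\|_{1/6}\le C\|1+r\|_1^2\,\|1+J\hat\chi\|_{1/4}\le Cn^6.\tag{14}$$

If $r=0$, iterating (10) gives instead $X_{PQ}\le Cq^{|P-Q|}$.

**Iteration.** Set $L_{j+1}=2L_j+2$ and $\mu_j=1/(12+6j)$. Let $a_j$ be the supremum of $\|X^\Lambda_{PQ}\|_{\mu_j}$ over $\operatorname{diam}\Lambda\le2L_j$ and $|P-Q|\ge L_j$.

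At scale $j+1$, apply (4) to the disjoint balls $B,B'$ of radius $L_j$ about $P,Q$, intersected with $\Lambda$. This bounds $X^\Lambda_{PQ}$ by at most $CL_j^{2d}$ terms of the form $X^BX^\Lambda X^{B'}$. The outer factors are independent, and each spans a distance $L_j$. Hölder's inequality and (14) give

$$a_{j+1}\le(CL_j)^{C(j+1)}a_j^2,\qquad\text{hence}\qquad2^{-j}\ln a_j\le\ln a_0+C\ln L_0.$$

Splitting according to whether $r=0$, and using (12), (14) and Cauchy–Schwarz,

$$a_0^{1/12}\le Cq^{L_0/12}+Cg^{1/2}L_0^{d}.$$

Choosing $L_0$ large and then $g$ small yields $a_j\le e^{-2^j}$.

For arbitrary $\Lambda$, take the largest $j$ with $L_j<|P-Q|$. By (4), $G_{xy}(0)\le Z\sum_{|P'-P|=L_j}X^B_{PP'}$. Since $G\le G^{\mu_j}$, its mean is at most $CZL_j^d\exp(-2^j\mu_j)$. This proves Result 1. ∎

### 2.3. Local pair amplitude

Now assume the hypothesis of Result 2. Put

$$\eta=\varepsilon/60,\quad\omega=e^{-(1+\eta)/g},\quad\kappa=e^{-(1-\eta)/g},\quad\Omega=\kappa/g,\quad m=\kappa/J\ge e^{\varepsilon/g}.$$

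The sites in $S_P^\pm=\{x\in P:\pm v_x\in[\Omega,2\Omega]\}$ are called *special*. A cell is *regular* if:

- $m/(4D)\le|S_P^\pm|\le m$, and at most $m$ sites have $|v_x|\le\kappa$;
- the sum of $J/|v_x|$ over sites with $|v_x|>\kappa$ is at most $(1-\eta/2)/D$;
- the sum $Y_P$ of $J/|v_x|$ over non-special sites with $|v_x|>\omega$ is at least $(1+\eta/2)/D$.

The respective means are $m/(2D)$, $gm/D$, $(1-\eta)/D$ and $(1+\eta-g\ln2)/D$. Since $J/\omega\le e^{-\varepsilon/(2g)}$, Bernstein's inequality bounds the probability of irregularity by $\exp(-ce^{\varepsilon/(2g)})$. A cell is *deep* if all cells within distance $g^{-2}$ lie in $\Lambda$ and are regular.

**Upper bound.** Let $R_P$ contain the special sites and those with $|v_x|\le\kappa$. Allow one special site per cell to have $1\le\lambda_x\le m^{3/4}$. Iterating (11) from $u_P\le1$ gives

$$u_P\le C\kappa\quad\text{within distance }g^{-2}/2\text{ of a deep cell.}\tag{15}$$

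**Lower bound.** Let all $\lambda_x=1$, and allow the couplings between special sites to be lowered to any values in $[J/2,J]$. We claim that distinct special sites $a,z$ in or next to a deep cell satisfy

$$G_{az}(0)\ge\gamma:=e^{-7\eta/g}.\tag{16}$$

Take $\theta=\eta/100$ and a cube of side $\ell=\lceil1/\theta\rceil$ containing the deep cell. Suppose $k_x\le\theta|v_x|$ for all sites that enter the sums $Y_P$ in this cube. Then $\nu_x\le2\theta$ by (8), so $\operatorname{sgn}(v_xv_y)\langle\sigma_x\sigma_y\rangle\ge1-8\theta$.

Use $f_x=1/(Y_Pv_x)$ on these sites in (9), and multiply by $J/(D\ell^d)$. The result is

$$\frac{1+2\theta}{1+\eta/2}\ge(1-8\theta)\Big(1-\frac1\ell-\frac J\omega\Big),$$

which is false. Some non-special $x$ in the cube therefore has $k_x>\theta|v_x|>\theta\omega$. By (15), $E_x\le C\kappa\le\Omega$.

Let $\phi_Q(\tau)=J\sum_{z\in Q\setminus\{x\}}G_{zx}(\tau)$ and $I=[-1/\Omega,1/\Omega]$. Some cell $Q$ coupled to $x$ has $\phi_Q(0)\ge c\omega$. The first term of (7) extends this bound to one half of $I$.

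For nearby special sites, (8) and (15) show that $|s_a|\ge1/2$, that $s_a$ has the sign of $v_a$, and that $E_a\le3\Omega$. Let $Q'\ne Q$ be adjacent to $Q$, and let $\tau\in I$. The second term of (7) gives

$$G_{ax}(\tau)\ge c\int_{-1/\Omega}^{\tau}\phi_Q\quad(a\in S^+_{Q'}),\qquad G_{ax}(\tau)\ge c\int_\tau^{1/\Omega}\phi_Q\quad(a\in S^-_{Q'}).$$

Summing over both sets gives $\phi_{Q'}\ge c\kappa\int_I\phi_Q$ on all of $I$. Each step to an adjacent cell thus costs a factor $cg$. At most $d\ell+5$ steps give $G_{ax}(0)\ge(cg)^{d\ell+5}\omega/\Omega\ge e^{-3\eta/g}$, and likewise for $z$. Now (6) proves (16).

### 2.4. Phase coherence

We pass to long distances by averaging over unpredictable routes [12], as in [13]. The scheme of good cells, detours and a second moment also underlies [6]. The local operation used here is a re-pairing of hops in staggered time windows, which allows routes to wander in imaginary time.

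**Colored hops.** A worldline configuration has positive weight $\prod_{\rm hops}(J\,dt)\exp(-\sum_xv_x\int n_x\,d\tau)$. Choose $\delta$ between $m^{-3/4}/\kappa$ and twice that value, with $\beta/\delta$ an even integer. Let $I_j=[(j-1)\delta,(j+1)\delta)$.

The *node* $(P,j)$ consists of the *slots* $(a,I_j)$, where $a\in S_P^+$ for even $j$ and $a\in S_P^-$ for odd $j$. Link each node to itself and to its $2d+2$ nearest neighbors. A hop between slots of linked nodes is *free* if it is the only event in both slots.

A free hop $a\to z$ at time $t$ carries the factor $\rho=e^{v_z(t-t_z)-v_a(t-t_a)}$, where $t_a,t_z$ are the slot centers. As $\Omega\delta\ll1$, we have $1/2\le\rho\le2$. Independently give each free hop color 1 or color 2, each with probability $1/(4\rho)$, and otherwise leave it uncolored. A colored hop then has weight exactly $J\,dt/4$.

**Bad nodes are sparse.** A node is *good* if its cell is deep and each of its links carries at least $2K$ colored hops. Given $\zeta>0$, take $K$ large and then $g$ small. We claim that any $n$ nodes over distinct cells, farther than $g^{-2}$ from the complement of $\Lambda$, satisfy

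$$\mathbb P(\text{all are bad})\le\zeta^n.\tag{17}$$

This probability includes the disorder, the worldlines and the colors.

Give hops extra weights that are symmetric in their endpoints and constant on each interval $[j\delta,(j+1)\delta)$. Let $F_j$ be the free energy with the correspondingly modified couplings, and $F$ the original one. Hölder's inequality for traces gives

$$\Big\langle\prod\text{extra weights}\Big\rangle\le\exp\Big(-\delta\sum_j(F_j-F)\Big).\tag{18}$$

A bad node fails in one of four ways. We bound $n$ failures of the same kind and in the same lattice direction.

1. *The cell is not deep.* At least $cg^{2d}n$ of the cells have disjoint neighborhoods of radius $g^{-2}$. The irregularity bound makes the probability $o(1)^n$ as $g\to0$.
2. *The cell is deep, but a link has fewer than $16K$ hops.* Give hops on these links weight $1/2$. Since $\partial F/\partial J_{az}=-2G_{az}(0)$, (16) and (18) bound the probability by $(2^{16K}e^{-cJm^2\delta\gamma})^n$. Here $Jm^2\delta\gamma\ge m^{1/4}\gamma\to\infty$.
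3. *The cell is deep, but a linked node has a slot with at least two events.* There are at most $m^n$ choices of slots. Give each event in them weight $\lambda=m^{3/4}$. By (15), $|\partial F/\partial\lambda_a|\le C\kappa$. The probability is at most $(m\lambda^{-2}e^{C\lambda\kappa\delta})^n\le(Cm^{-1/2})^n$.
4. *A link has at least $16K$ free hops but fewer than $2K$ colored ones.* Each free hop is colored with probability at least $1/4$, so this has probability at most $e^{-cKn}$.

Among $n$ bad nodes, at least $cn$ share a kind and a direction. Summing over the at most $C2^n$ choices proves (17).

**Re-pairing.** To each node $\alpha$ assign formal unit vectors $o_\alpha$ and $i_\alpha$. A hop of type $e=(\alpha\to\alpha')$ has *margin* $[e]=o_\alpha+i_{\alpha'}$. Let $J_e$ be $J/4$ times the overlap of the two windows, and define

$$\Phi(p)=\sum_{(n_e):\ \sum n_e[e]=p}\ \prod_e\frac{J_e^{n_e}}{n_e!}.$$

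Condition on everything except the times, colors and pairing of the colored hops. In particular, keep their departure and arrival slots. Any matching of these slots along links is allowed, since each slot retains its single event.

Let $p_1,p_2$ be the total margins of the two colors. Their sum $\bar p$ is fixed. The number of colored matchings with type counts $n_e^1,n_e^2$ is proportional to $1/\prod_e n_e^1!\,n_e^2!$. Hence $p_1$ has conditional law

$$\pi(p)\propto\Phi(p)\Phi(\bar p-p).$$

Take distinct nodes $\alpha,\alpha'$ with the same window. Put $u=o_\alpha+i_{\alpha'}$ and $u'=o_{\alpha'}+i_\alpha$. Let $\Sigma$ be the sum of $G_{az}(0)$ over sites $a$ of $\alpha$ and $z$ of $\alpha'$. Then

$$\Sigma\ge\Big\langle\frac{\Phi(p_2-u)}{\Phi(p_2)}\Big\rangle,\qquad\Sigma\ge\Big\langle\frac{\Phi(p_1-u')}{\Phi(p_1)}\Big\rangle.\tag{19}$$

To prove the first bound, fix everything except the pairing and times of the color-2 hops. Their total weight is $p_2!\,\Phi(p_2)$, in multi-index notation. Now place $b_a$ at the center of one of their departure slots in $\alpha$, place $b_z^\dagger$ at the center of one of their arrival slots in $\alpha'$, and match the remaining slots. The total weight of these choices is $p_2!\,\Phi(p_2-u)$.

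These are colored configurations contributing to $\Sigma$, with sources counted as events. The fixed data can be recovered from each of them, so none is counted twice. The second bound follows in the same way, using $G_{az}=G_{za}$.

Combining the two bounds by the arithmetic-geometric mean inequality,

$$\Sigma\ge\Big\langle\sum_p\Big[\pi(p)\,\pi(p+u)\,\frac{\Phi(p-u')}{\Phi(p+u)}\Big]^{1/2}\Big\rangle,$$

where terms with $\pi(p+u)=0$ are omitted. Note that $u+u'=[\alpha\to\alpha]+[\alpha'\to\alpha']$. The last ratio is therefore $(2/J\delta)^2$ times the mean of $n^1_{\alpha\to\alpha}n^1_{\alpha'\to\alpha'}$ given $p_1=p+u$. That mean is at least the conditional probability that the product is nonzero. Using $\sqrt{ab}\ge\min(a,b)$,

$$\Sigma\ge\frac2{J\delta}(1-\mathcal D),\qquad\mathcal D=\Big\langle\sum_p|\pi(p)-\pi(p+u)|+\mathbf 1\{n^1_{\alpha\to\alpha}n^1_{\alpha'\to\alpha'}=0\}\Big\rangle.\tag{20}$$

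The indicator has overall mean at most $2\zeta+2\cdot4^{-K}$. It remains to show that $\pi$ is nearly invariant under the shift $u$.

**Shifting along a route.** Condition also on the pairing. The colors are then independent fair coins. Take a self-avoiding route of good nodes from $\alpha$ to $\alpha'$. For each step $\xi\to\xi'$,

$$i_{\xi'}-i_\xi=[\xi\to\xi']-[\xi\to\xi]=[\xi'\to\xi']-[\xi'\to\xi].$$

Use the orientation that carries more colored hops. Summing over steps and adding $[\alpha\to\alpha]$ gives $u=\sum c_e[e]$ with $c_e\in\{0,\pm1\}$. Every type used has $n_e\ge K$ colored hops.

Pick one hop uniformly from each type used. Force its color to be 1 if $c_e=1$ and 2 if $c_e=-1$. Let $L^+$ be the resulting density relative to fair coins, and define $L^-$ by forcing the opposite colors. The two resulting laws of $p_1$ differ by exactly the shift $u$.

For two routes with $O$ common nodes, and a fixed choice of sign, independence of the coins gives

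$$\mathbb E_{\rm coins}LL'=\prod_{\text{common types}}(1\pm1/n_e)\le(1+1/K)^{2O}.$$

Average $L^\pm$ over a random route to obtain $\bar L^\pm$, setting $L^\pm=0$ if the construction of the route fails. The mean of the sum in (20) is at most $\mathbb E|\bar L^+-1|+\mathbb E|\bar L^--1|$. For two independently drawn routes,

$$\mathbb E(\bar L^\pm-1)^2\le\mathbb Ee^{2O/K}-1+2\,\mathbb P(\text{failure}).\tag{21}$$

**Choice of routes.** First let the two cells be separated by $n$ along the first axis. We use two spatial coordinates and a third coordinate. The third is spatial for $d\ge3$. For $d=2$ it is the window index, and we take $\beta/\delta>2n+4$.

By Theorem 1.1 of [12], there is an integer process $S_t$ with $S_0=0$ and steps $\pm1$ such that, for all $s$ and $t\ge1$,

$$\mathbb P(S_{i+t}=s\mid S_0,\dots,S_i)\le Ct^{-3/4}.\tag{22}$$

Let $(y_i)$ and $(h_i)$ be independent copies of $(S_{\min(i,n-i)})$, extended by zero outside $[0,n]$. The *guide* is the planar staircase through the points $(i,y_i)$, $0\le i\le n$. A planar point $(i,y)$ is *blocked* if some node $(i,y,h)$ with $|h-h_i|\le1$ is bad. Clusters and adjacency of blocked points include diagonal neighbors.

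Consider the unblocked points that lie on the guide or are adjacent to a blocked cluster meeting it. These connect the two ends unless a blocked cluster contains or surrounds an end. Indeed, a separating circuit in their complement must cross the guide at a blocked point, and each successive point of that circuit must then be blocked too. By (17), failure has probability at most $C\zeta$.

Choose a self-avoiding connection and lift it to height $h_i$, changing height just before changing column. This gives a route of good nodes. Points too close to the boundary for (17) to apply are declared unblocked, and routes using them are discarded. For fixed $n$, the probability of discarding vanishes as $\Lambda\uparrow\mathbb Z^d$.

For two routes put $d_i=|y_i-y_i'|+|h_i-h_i'|$. Group the points blocked for either route into components, joining points at $\ell^\infty$ distance at most two. A common node projects either onto both guides, with $d_i\le C$, or next to a component that comes within distance one of both guides.

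A component of this kind with $s$ points accounts for at most $18s$ common nodes. Since $y,y',h,h'$ are 1-Lipschitz, it comes within distance two of some $(i,y_i)$ with $d_i\le Cs$. For each $i$ there are at most $C^s$ possible components. By (17), any $s$ given points are all blocked with probability at most $(6\zeta)^s$. Summing over families of disjoint components,

$$\mathbb E[e^{2O/K}\mid y,h,y',h']\le\exp\sum_{i=0}^n\Big(\frac CK\mathbf 1_{d_i\le C}+\sum_{s\ge\max(1,d_i/C)}(C\zeta)^s\Big)\le e^{\zeta'V}.$$

Here $V=\sum_{0\le i\le n/2}e^{-d_i}$, and $\zeta'\to0$ as $\zeta\to0$ and $K\to\infty$.

By (22), the conditional mean of $e^{-d_{i+t}}$, given the four walks up to $i$, is at most $Ct^{-3/2}$ for $i+t\le n/2$. This is summable. Ordering the indices in $V^k$ therefore gives $\mathbb EV^k\le k!\,C^k$, so $\mathbb Ee^{2O/K}\le(1-C\zeta')^{-1}$. By (21), $\mathbb E\mathcal D$ can be made less than $1/(8d)$, uniformly in $n$, for all large $\Lambda$.

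Markov's inequality and (20) now give $\Sigma\ge1/(J\delta)$ with disorder probability at least $1-1/(4d)$. In that case some pair of special sites in the two cells has $G_{az}(0)\ge m^{-1/4}/2$.

Any two cells are joined by at most $d$ axis-parallel segments. With probability at least $1/2$, the last bound holds on every segment and all corner cells are deep. Inequalities (6) and (16) then join the segments, giving a pair of sites in the end cells with $G(0)\ge(c\gamma m^{-1/4})^d$. Sites within a cell are statistically equivalent, so (3) holds with $c_*=(c\gamma m^{-1/4})^d/(2M^2)$. ∎

## 3. Interpretation

### 3.1. Localization as cause of the transition

At fixed $g$, stronger localization means smaller $Z$. The mean-field gap does not depend on $Z$, and (1) contains no pair-breaking term. Result 1 shows that shrinking the localization volume is nevertheless enough to destroy superconductivity, even in the ground state. For $M=1$ it gives decay for nearest-neighbor hard-core bosons at strong disorder in every dimension.

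The range $e^{1/(eg)}<Z<e^{(1-\varepsilon)/g}$ is superconducting in the cavity theory [3], but has no long-range order on our lattices at small $g$. The two statements concern different geometries. Heuristically, the exponential growth of a tree lets rare resonances support order. In finite dimensions the resonant cells have density $O(g)$ by (12), and the iteration of Section 2.2 shows that they cannot do so.

### 3.2. Range of coexistence

Every orbital in (1) is localized, so Result 2 establishes the coexistence proposed in [1,2] within this model. The two results place every boundary between decay and order at

$$g\ln Z=1+o(1).$$

For $d\ge3$ and $Z\ge e^{(1+\varepsilon)/g}$, they also give $g\ln(1/T_C)=1+o(1)$. The criterion used in [1] is thus both necessary and sufficient at the level of the exponent.

We have not computed $g_0$ or the prefactor of $Z_c$, so the coexistence width of 20% estimated in [1] is not tested. The phases are distinguished by pair correlations, and transport is not treated. The model has positive pair hopping, no Coulomb interaction and no unpaired electrons. It therefore does not decide the mechanism in Bi-2212 itself, where impurities also break $d$-wave pairs.

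## 4. Conclusion

At weak coupling the Ma–Lee model has both a superconducting ground state and a ground state without pair coherence in every dimension $d\ge2$. The change occurs at $Z=e^{(1+o(1))/g}$. To exponential accuracy, localized carriers become superconducting when the level spacing in a localization volume falls below the BCS gap.
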